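\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def \mr {{\mathbb R}}
\def \mc {{\mathbb C}}
\def \mch {{\mathcal H}}
\def \mcr {{\mathcal R}}
\def \mcb {{\mathcal B}}
\def \mcg {{\mathcal G}}
\def \mcf {{\mathcal F}}
\def \p {\partial}
\def \eps {\epsilon}
\def \la {\lambda}
\def \ha {{\frac12}}
\def \lan {\langle}
\def \ran {\rangle}
\def \intx {\mathring{X}}
\newcommand{\dvol}{d\operatorname{vol}}
\numberwithin{equation}{section}
\title[The Final State of Nonlinear Waves]{Radiation Fields and the Final State of Nonlinear Waves on Asymptotically Hyperbolic Manifolds and Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}\label{intro}

This article uses radiation fields to determine the long time behavior of large nonlinear waves. We study the equation $\Box_G\phi=W'(\phi)$ on static space-times whose optical metric is asymptotically hyperbolic and even. The exterior of the de Sitter--Schwarzschild black hole belongs to this class. We prove that if $W$ is real analytic, and linear waves decay exponentially with a finite loss of derivatives, then {\it every bounded solution converges to a single static solution}. The solution need not be small or symmetric, and there may be trapped geodesics. In three space dimensions, and for coercive potentials such as the Higgs potential, this applies to {\it all} smooth data. On the black hole we also show that an open and dense set of data converge to a local minimum of $W.$

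Radiation fields go back to Friedlander \cite{fried} and, on hyperbolic space, to Lax and Phillips \cite{lp}. S\'a Barreto \cite{sb} constructed them on asymptotically hyperbolic manifolds, showed that they are unitary on the absolutely continuous subspace, and proved a support theorem for them. So, apart from its bound states, a linear wave is accounted for by what it radiates. The corresponding nonlinear question is what remains once the radiation has left. The expected answer, a static solution or a family of solitons, is known as global attraction or soliton resolution, see \cite{kk} and the references there.

For large solutions of non-integrable Hamiltonian equations this has been proved mostly for point interactions \cite{kk} or under radial symmetry, as in \cite{dkm}. Without symmetry, the energy critical Euclidean wave equation was resolved along a sequence of times in \cite{djkm}, and Chen, Holmer and Shen \cite{chs} have shown that for that equation the limiting profile may depend on the sequence. On hyperbolic space, large solutions of defocusing equations scatter \cite{ss}. On black holes, the results known to us concern small data \cite{hv}, defocusing nonlinearities for which a Morawetz inequality excludes non-trivial static solutions \cite{bs}, or spherical symmetry, as in the numerical study \cite{brz}. To our knowledge, the theorems below are the first to give the final state of arbitrary large solutions on a black hole when there are many static solutions and no symmetry.

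The results are stated in section \ref{state}, and the black hole is discussed as an example in section \ref{bh}.

In section \ref{supth} we prove a support theorem for linear equations with a time dependent potential. Near infinity it is a Carleman estimate of the type used in \cite{sb}, following Alinhac \cite{ali}. Related estimates are in \cite{ma,ik,ass}, and they have been applied to non-radiating nonlinear waves in \cite{bsb,as}. Such estimates depend on convexity, which fails at trapped geodesics. To cross the trapped set we use analyticity in time.

Section \ref{energy} contains the energy estimates, which rely on the red-shift vector field of Dafermos and Rodnianski \cite{dr}. In section \ref{rigid} we show that a solution which is bounded with its derivatives for all times is analytic in time, and is therefore static if it does not radiate. The analyticity argument adapts one of Hale and Raugel \cite{hr}. The idea of combining it with unique continuation is due to Joly and Laurent \cite{jl1,jl2}, who used it for damped waves. In our case there is no damping, and energy is lost only at infinity.

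In section \ref{conv} we show that the radiation field controls the time derivative of the solution in the whole manifold. This allows us to use the \L ojasiewicz--Simon inequality \cite{simon}, as Haraux and Jendoubi \cite{hj} did in the presence of damping, and gives the uniqueness of the limit. Section \ref{large} treats arbitrary data and generic data.

The background metric is fixed throughout. We do not treat metrics that are not even, nor rotating black holes, for which the energy is not monotone.

\section{Asymptotically Hyperbolic Manifolds, Horizons and Radiation Fields}\label{state}

Let $X$ be a compact connected manifold of dimension $n+1,$ $n\geq1,$ with non-empty boundary. Let $g$ be a Riemannian metric on its interior $\intx$ such that, in a collar $[0,\eps)_x\times \p X,$
\begin{gather}
g=\frac{dx^2+h(x^2,y,dy)}{\kappa^2x^2}. \label{met}
\end{gather}
Here $h(\mu,\cdot)$ is a family of metrics on $\p X,$ smooth up to $\mu=0,$ and $\kappa>0$ is constant on each component of $\p X.$ For $\kappa=1$ these are the even asymptotically hyperbolic metrics of \cite{guil}. We allow different constants because the two horizons of a black hole have different surface gravities.

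Let $\Sigma$ be $X$ with the smooth structure in which $\mu=x^2$ is a boundary defining function. Fix a function $N>0$ on $\intx$ with $N^2\in C^\infty(\Sigma)$ and $N^2=\kappa^2\mu e^{2\omega}$ near the boundary, where $\omega\in C^\infty(\Sigma).$ We consider the Lorentzian metric $G=N^2(-dt^2+g).$ In terms of $s=t+\kappa^{-1}\log x,$
\begin{gather}
G=e^{2\omega}\left(-\kappa^2\mu\, ds^2+\kappa\, ds\,d\mu+h\right), \label{gs}
\end{gather}
which is smooth and non-degenerate up to $\mu=0.$ With $\vartheta=e^{n\omega}(\det h)^{\ha},$ the wave operator $\Box_G=\operatorname{div}\operatorname{grad}$ is given there by
\begin{gather}
e^{2\omega}\Box_G=\frac4\kappa\p_s\p_\mu+4\p_\mu\mu\p_\mu+\frac{\p_\mu\vartheta}{\vartheta}\Big(\frac2\kappa\p_s+4\mu\p_\mu\Big)+\frac1\vartheta\sum_{i,j}\p_{y_i}\vartheta h^{ij}\p_{y_j}. \label{boxs}
\end{gather}

Choose $\beta\in C^\infty(\intx)$ with $|d\beta|_g<1,$ such that $\beta-\kappa^{-1}\log x+\mu$ is locally constant near the boundary. One may take a function of $x$ which vanishes outside the collar. Let $\tau=t+\beta.$ Then $G$ is smooth on $\mr_\tau\times\Sigma,$ the slices $\{\tau=\text{const}\}$ are space-like up to the boundary, and $\mr\times\p\Sigma$ is a null hypersurface, the {\it horizon}. Future directed causal curves can leave through it, but cannot enter. So the forward Cauchy problem needs no boundary condition: one extends the metric and the data to a closed manifold containing $\Sigma,$ solves, and restricts. We write
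\begin{gather*}
\phi[\tau]=(\phi(\tau),\p_\tau\phi(\tau)),\qquad \mch^\sigma=H^{1+\sigma}(\Sigma)\times H^\sigma(\Sigma),\qquad \sigma\geq0,
\end{gather*}
and denote the norm of $\mch^\sigma$ by $\|\cdot\|_\sigma.$

We study the system
\begin{gather}
\Box_G\phi=W'(z,\phi),\qquad \phi:[0,\infty)\times\Sigma\longrightarrow\mr^l, \label{nlw}
\end{gather}
where $W'$ and $W''$ denote the gradient and Hessian in $\phi$ of a real valued function $W(z,\phi).$ We always assume that $W$ is {\it analytic in $\phi$}. This means that every bounded subset of $\mr^l$ has a neighborhood $\mathcal O\subset\mc^l$ such that $W$ extends smoothly to $\Sigma\times\mathcal O,$ holomorphically in the second variable. The {\it forward radiation field} of $\phi$ is
\begin{gather*}
\mcr_+\phi=\p_\tau\phi|_{\p\Sigma}.
\end{gather*}

To compare with \cite{sb}, suppose that $\kappa=1$ and $N=x$ near $\p X,$ and let $\Delta$ be the positive Laplacian of $g.$ Then
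\begin{gather*}
-N^{\frac n2+2}\,\Box_G\,N^{-\frac n2}=\p_t^2+\Delta-\frac{n^2}{4}+N^2q_0,\qquad q_0\in C^\infty(\Sigma).
\end{gather*}
So $u=N^{\frac n2}\phi$ solves a semilinear shifted wave equation, and $\mcr_+\phi$ is Friedlander's limit of $x^{-\frac n2}\p_tu(s-\log x,x,y)$ as $x\to0.$ Since $q_0$ can be absorbed into $W,$ \eqref{nlw} includes $(\p_t^2+\Delta-1)u=\pm u^3$ when $n=2.$

The density $d\nu=N^{n+2}\dvol_g$ is smooth and positive on $\Sigma.$ For $\psi\in C^\infty(\Sigma)$ let $|d\psi|^2=N^{-2}|d\psi|_g^2,$ which equals $e^{-2\omega}(4\mu|\p_\mu\psi|^2+|d_y\psi|_h^2)$ near the boundary. Let $L$ be the symmetric operator with $\int L\psi\cdot\psi\,d\nu=\int|d\psi|^2d\nu.$ Then
\begin{gather}
\Box_G=-a\p_\tau^2+B\p_\tau-L, \label{boxt}
\end{gather}
where $a\in C^\infty(\Sigma)$ is positive and $B$ is a first order operator on $\Sigma.$ By \eqref{gs}, $\int B\psi\cdot\psi\,d\nu=-\int_{\p\Sigma}|\psi|^2dS,$ where $dS=\vartheta\,dy.$ Define
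\begin{gather*}
J(\psi)=\int_\Sigma\Big(\ha|d\psi|^2+W(z,\psi)\Big)d\nu,\qquad E(\tau)=\ha\int_\Sigma a|\p_\tau\phi|^2d\nu+J(\phi(\tau)).
\end{gather*}
It follows that solutions of \eqref{nlw} satisfy
\begin{gather}
E'(\tau)=-D(\tau),\qquad D(\tau)=\int_{\p\Sigma}|\mcr_+\phi(\tau,y)|^2dS. \label{flux}
\end{gather}
A {\it static solution} is a $Q\in C^\infty(\Sigma;\mr^l)$ with $LQ+W'(z,Q)=0.$ It is {\it non-degenerate} if $L+W''(z,Q)$ is injective on smooth functions, and {\it stable} if the quadratic form of this operator is non-negative.

Our only further assumption on the geometry concerns one linear equation.

\begin{defn}\label{gap} We say that $G$ has a {\it spectral gap} if there exist $c>0,$ an integer $k_0\geq1,$ and a finite dimensional, translation invariant space $\mcf$ of smooth solutions of $\Box_G\phi=\phi,$ with the following property. For every integer $j\geq0,$ every solution of this equation with data in $\mch^{j+k_0}$ differs from an element of $\mcf$ by $O(e^{-c\tau})$ in $\mch^j,$ as $\tau\to\infty.$
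\end{defn}

This is the usual resonance expansion. Vasy \cite[Lemma 3.1]{vasy} proves that if the geodesic flow is non-trapping, or mildly trapping in his sense, there are $c>0$ and $k_1$ such that, for all large $k,$ the forward solution with a source in $e^{-c\tau}H^{k+k_1}$ is a finite sum of smooth modes $\tau^ie^{\zeta\tau}\psi(z)$ plus an element of $e^{-c\tau}H^k.$ Cutting off in time and taking traces gives Definition \ref{gap}. Mild trapping includes the normally hyperbolic trapped sets of \cite{wz}, and the hyperbolic ones which satisfy the pressure condition of \cite{nz}.

The main result is

\begin{thm}\label{main} Suppose that $G$ has a spectral gap. Let $\phi\in C^\infty([0,\infty)\times\Sigma;\mr^l)$ be a solution of \eqref{nlw} with $\sup|\phi|<\infty.$ Then there exist a static solution $Q$ and $\delta>0$ such that, for every $k,$
\begin{gather}
\|\phi(\tau)-Q\|_{C^k(\Sigma)}+\|\p_\tau\phi(\tau)\|_{C^k(\Sigma)}\leq C_k(1+\tau)^{-\delta}. \label{rate}
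\end{gather}
If $Q$ is non-degenerate, the convergence is exponential. Moreover
\begin{gather}
E(0)=J(Q)+\|\mcr_+\phi\|^2_{L^2([0,\infty)\times\p\Sigma)}. \label{unit}
\end{gather}
\end{thm}

There is no restriction on the dimension, or on the sign or growth of $W.$ Equation \eqref{unit} is the nonlinear counterpart of the unitarity of the radiation field. The counterpart of the support theorem is

\begin{thm}\label{rig} Suppose that $G$ has a spectral gap. Let $U$ be a solution of \eqref{nlw} on $\mr\times\Sigma$ which is bounded together with each of its derivatives. If $\mcr_+U$ vanishes on $\mr\times Y$ for one component $Y$ of $\p\Sigma,$ then $U$ is static.
\end{thm}

In particular, by \eqref{flux}, every smooth time periodic solution is static. In the physical dimension we can also remove the assumption of boundedness.

\begin{thm}\label{all} Let $n=2$ and suppose that $G$ has a spectral gap. Let $W=W(\phi)$ be real analytic, and suppose that for some $c,C>0$ and $p<5,$
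\begin{gather}
W(\phi)\geq c|\phi|^2-C,\qquad |W''(\phi)|\leq C(1+|\phi|)^{p-1}. \label{coer}
\end{gather}
Then for all smooth data the solution of \eqref{nlw} is global and bounded, and so converges to a static solution as in Theorem \ref{main}. For a residual set of data in $C^\infty(\Sigma;\mr^l)^2$ the limit is stable.
\end{thm}

\section{The de Sitter--Schwarzschild Black Hole}\label{bh}

Let $m,\Lambda>0$ with $9\Lambda m^2<1,$ and let
\begin{gather*}
G=-f\,dt^2+f^{-1}d\varrho^2+\varrho^2g_{\mathbb S^2},\qquad f=1-\frac{2m}{\varrho}-\frac{\Lambda\varrho^2}{3},
\end{gather*}
on the region between the positive roots $\varrho_-<\varrho_+$ of $f.$ Here $N^2=f$ and $g=d\varrho_*^2+\varrho^2f^{-1}g_{\mathbb S^2},$ where $d\varrho_*=f^{-1}d\varrho.$ Near $\varrho_\pm$ let $\kappa=\ha|f'(\varrho_\pm)|$ and $x=e^{-\kappa|\varrho_*|}.$ Then $x^2$ is a smooth function of $\varrho$ with a simple zero at $\varrho_\pm.$ So \eqref{met} holds, and $\Sigma=[\varrho_-,\varrho_+]\times\mathbb S^2.$

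The geodesics tangent to $\{\varrho=3m\}$ are trapped, and the trapping is normally hyperbolic. The resonances and the decay of linear waves were studied in \cite{sbz,boha,msv}. The expansion quoted after Definition \ref{gap} is proved for this metric in \cite{vasy}, see also \cite{pv}. Thus $G$ has a spectral gap and Theorems \ref{main}, \ref{rig} and \ref{all} apply.

The limit need not be constant. Let $l=1$ and $W=\frac\la4(\phi^2-1)^2,$ with $\la$ greater than the least eigenvalue of $L$ on functions which are odd with respect to the equator. Minimizing $J$ among such functions gives a non-constant static solution. However, such limits are exceptional.

\begin{thm}\label{hair} On the de Sitter--Schwarzschild black hole, let $l=1$ and let $W$ be as in Theorem \ref{all}, with non-degenerate critical points. Then for an open and dense set of smooth data, the solution of \eqref{nlw} converges exponentially to a constant at which $W$ has a local minimum.
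\end{thm}

This is proved in section \ref{large}. The geometric ingredient is the following version of an observation of Casten and Holland \cite{ch} and Matano \cite{mat}.

\begin{lemma}\label{boch} On this space-time, if $l=1$ and $W=W(\phi),$ every stable static solution is constant.
\end{lemma}
\begin{proof} The Riemannian metric $N^2(dt^2+g)$ is Einstein with constant $\Lambda.$ On functions independent of $t$ its positive Laplacian is $L.$ Bochner's formula and $LQ=-W'(Q)$ give
\begin{gather*}
-\ha L|dQ|^2=|\nabla^2Q|^2+\left(W''(Q)+\Lambda\right)|dQ|^2.
\end{gather*}
Since $|dQ|^2\in C^\infty(\Sigma),$ the integral of the left hand side with respect to $d\nu$ is zero. The functions $\psi_\eps=(|dQ|^2+\eps^2)^\ha$ are smooth on $\Sigma,$ and $|d\psi_\eps|\leq|\nabla^2Q|.$ So stability gives
\begin{gather*}
0\leq\limsup_{\eps\to0}\int\left(|d\psi_\eps|^2+W''(Q)\psi_\eps^2\right)d\nu\leq-\Lambda\int|dQ|^2d\nu. \qedhere
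\end{gather*}
\end{proof}

\section{The Support Theorem}\label{supth}

This section does not use the spectral gap. Its goal is to prove

\begin{thm}\label{supp} Let $Y$ be a component of $\p\Sigma,$ and let $0\leq\alpha<\kappa|_Y.$ Let $v$ and $V$ be smooth functions on $\mr\times\Sigma,$ with values in $\mc^l$ and in the $l\times l$ matrices, such that $\Box_Gv=Vv.$ Suppose that $V$ is bounded and that each derivative of $v$ is $O(e^{\alpha|\tau|}).$ Suppose also that one of the following holds:
\begin{enumerate}
\item[(a)] $v$ and $V$ extend smoothly to $\{|\operatorname{Im}\tau|<\rho\}\times\Sigma,$ for some $\rho>0,$ holomorphically in $\tau;$
\item[(b)] $V$ is independent of $\tau.$
\end{enumerate}
If $v=0$ on $\mr\times Y,$ then $v=0.$
\end{thm}

\begin{proof} In case (b), the convolutions of $v$ in $\tau$ with Gaussians are entire in $\tau$ and satisfy the same hypotheses. So we may assume (a). There are three steps.

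\noindent{\it Step 1: $v$ vanishes to infinite order at $\mr\times Y.$} Let $v_k=\p_\mu^kv|_{\mu=0},$ in the coordinates $(s,\mu,y),$ and suppose that $v_0=\dots=v_{k-1}=0.$ Applying $\p_\mu^{k-1}$ to the equation and using \eqref{boxs} we find
\begin{gather*}
\p_sv_k+k\kappa v_k=0.
\end{gather*}
So $v_k=e^{-k\kappa s}v_k(0,y).$ As $v_k=O(e^{\alpha|s|})$ when $s\to-\infty,$ and $\alpha<\kappa,$ it follows that $v_k=0.$ By Taylor's formula, each derivative of $v$ is then $O(\mu^ke^{\alpha|s|})$ near $Y,$ for every $k.$

\noindent{\it Step 2: $v$ vanishes near $\mr\times Y.$} We use the coordinates $(t,r,y),$ where $\mu=e^{-2\kappa r},$ so that $s=t-r.$ In them
\begin{gather*}
N^2\Box_G=-\p_t^2+\vartheta^{-1}\p_r\vartheta\p_r+\kappa^2\mu\,\vartheta^{-1}\sum_{i,j}\p_{y_i}\vartheta h^{ij}\p_{y_j}.
\end{gather*}
Let $\Gamma(r)$ be the symmetric operator on $L^2(Y,dS)$ whose quadratic form is $\kappa^2\mu\int_Y|d_yf|^2_{h(\mu)}dS.$ For $r_0$ large,
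\begin{gather}
-\Gamma'(r)\geq\kappa\,\Gamma(r),\qquad r\geq r_0. \label{convex}
\end{gather}
Let $P=\p_t^2-\p_r^2+\Gamma(r).$ For $\la\geq1$ write
\begin{gather*}
P_\la=e^{\la r}Pe^{-\la r}=P_1+2\la\p_r,\qquad P_1=P-\la^2.
\end{gather*}
Let $f$ be real, smooth, and compactly supported in $\{r>r_0\},$ and let $\|\cdot\|$ be the norm of $L^2(dt\,dr\,dS).$ Integration by parts gives $\lan P_1f,\p_rf\ran=-\ha\lan\Gamma'f,f\ran.$ So by \eqref{convex}
\begin{gather*}
\|P_\la f\|^2\geq\|P_1f\|^2+4\la^2\|\p_rf\|^2+2\kappa\la\lan\Gamma f,f\ran.
\end{gather*}
On the other hand,
\begin{align*}
\|\p_tf\|^2+\la^2\|f\|^2&=\|\p_rf\|^2+\lan\Gamma f,f\ran-\lan P_1f,f\ran\\
&\leq\|\p_rf\|^2+\lan\Gamma f,f\ran+\frac{1}{2\la^2}\|P_1f\|^2+\frac{\la^2}{2}\|f\|^2.
\end{align*}
Together these give
\begin{gather}
\la\left(\|\p_tf\|^2+\|\p_rf\|^2+\lan\Gamma f,f\ran+\la^2\|f\|^2\right)\leq C\|P_\la f\|^2. \label{carle}
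\end{gather}

Let $\chi(r)$ be smooth, equal to $0$ for $r\leq r_0+\ha$ and to $1$ for $r\geq r_0+1,$ and let $w=\chi v/\cosh(\kappa t).$ By Step 1, each derivative of $w$ is $O(e^{-kr-(\kappa-\alpha)|t|})$ for every $k.$ Hence \eqref{carle} holds for the real and imaginary parts of the components of $e^{\la r}w.$ The equation gives
\begin{gather*}
|Pw|\leq C\left(|w|+|\p_tw|+|\p_rw|+\mu^\ha|d_yw|\right)+R,
\end{gather*}
where $R\in L^2$ is supported in $\{r\leq r_0+1\}.$ For large $\la$ the terms in parentheses are absorbed by the left hand side of \eqref{carle}, and we obtain $\|e^{\la r}w\|\leq Ce^{\la(r_0+1)}.$ Letting $\la\to\infty$ shows that $v=0$ for $r>r_0+1.$

\noindent{\it Step 3: $v$ vanishes everywhere.} Fix $t_0\in\mr.$ For $|\xi|<\rho$ and $z\in\intx$ let $\widetilde v(\xi,z)=v(t_0+\beta(z)+i\xi,z),$ and define $\widetilde V$ in the same way. In the static coordinates $N^2\Box_G=-\p_t^2-N^2L.$ So, by analytic continuation,
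\begin{gather*}
(-\p_\xi^2+N^2L)\widetilde v=-N^2\widetilde V\widetilde v,
\end{gather*}
and $\widetilde v=0$ for $z$ near $Y.$ This is an elliptic system with real scalar principal part and smooth coefficients on the connected manifold $(-\rho,\rho)\times\intx.$ By Aronszajn's theorem \cite{aron}, a solution of such a system which vanishes on an open set is zero. Setting $\xi=0$ ends the proof, since $t_0$ is arbitrary.
\end{proof}

\section{Energy Estimates}\label{energy}

The energy $E$ does not control $\p_\mu\phi$ at the horizon. The next lemma repairs this. It is the red-shift argument of \cite{dr}.

\begin{lemma}\label{red} Let $W=W(\phi),$ and let $\phi$ be a smooth solution of \eqref{nlw} on $[0,T)\times\Sigma$ along which $W(\phi)\geq c|\phi|^2,$ $c>0.$ Then, with $C$ depending only on $G$ and $c,$
\begin{gather*}
\|\phi[\tau]\|_0^2\leq C\Big(\|\phi[0]\|_0^2+\int_\Sigma W(\phi(0))d\nu\Big),\qquad 0\leq\tau<T.
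\end{gather*}
\end{lemma}
\begin{proof} The tensor $\mathbb T=d\phi\otimes d\phi-\ha\left(G^{-1}(d\phi,d\phi)+2W\right)G$ is divergence free. For a vector field $Z$ let $K^Z=\ha\mathbb T^{ij}(\mathcal L_ZG)_{ij},$ the divergence of $\mathbb T(Z,\cdot).$ Let $\mathbf e$ be $W$ plus the sum of the squares of all first derivatives of $\phi.$

In the coordinates $(s,\mu,y),$ the fields $\p_s$ and $-\p_\mu$ are causal and future directed. Take $Z_0=-\p_\mu+\ell\mu(\p_s-\p_\mu),$ $\ell>0.$ At $\mu=0,$ equation \eqref{gs} gives
\begin{gather*}
e^{2\omega}K^{Z_0}=2|\p_\mu\phi|^2+\frac{2\ell}{\kappa}|\p_s\phi|^2+\frac\ell2\left(|d_y\phi|_h^2+2e^{2\omega}W\right)+O\left(|\p_s\phi||\p_\mu\phi|+|d_y\phi|^2+W\right),
\end{gather*}
where the last term is independent of $\ell.$ Fix $\ell$ large. Then $K^{Z_0}\geq c_1\mathbf e,$ $c_1>0,$ at $\mu=0,$ and by continuity, after decreasing $c_1,$ on some set $\{\mu\leq\mu_0\}.$

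Let $Z=\p_\tau+\chi Z_0,$ where $\chi(\mu)\geq0$ is supported in the collar and equals $1$ for $\mu\leq\mu_0.$ It is time-like and future directed on all of $\mr\times\Sigma.$ So $E_Z(\tau)=\int\mathbb T(Z,-\nabla\tau)d\nu$ is comparable to $\int\mathbf e\,d\nu.$ The flux of $\mathbb T(Z,\cdot)$ through the horizon is non-negative, and $K^{\p_\tau}=0.$ Away from $\{\mu<\mu_0\}$ the density of $E$ controls $\mathbf e.$ Thus the divergence theorem and \eqref{flux} give
\begin{gather*}
E_Z'\leq-\int K^Zd\nu\leq-c_2E_Z+CE(\tau)\leq-c_2E_Z+CE(0),\qquad c_2>0,
\end{gather*}
and the lemma follows.
\end{proof}

From now on we assume that $G$ has a spectral gap. Let $S(\tau),$ $\tau\geq0,$ be the solution operator of $\Box_G\phi=\phi.$ We show that the loss of derivatives in Definition \ref{gap} can be made arbitrarily small.

\begin{prop}\label{decay} There exists $\gamma>0$ such that, for all $\sigma\geq0$ and $0<\eps\leq\ha,$
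\begin{gather}
\|S(\tau)\|_{\mch^{\sigma+\eps}\to\mch^\sigma}\leq C_{\sigma,\eps}\,e^{-\gamma\eps\tau}. \label{dec}
\end{gather}
\end{prop}
\begin{proof} We claim that the eigenvalues of $\p_\tau$ on the complexification of $\mcf$ have negative real parts. Let $e^{\zeta\tau}\psi,$ $\psi\neq0,$ be a solution with $\operatorname{Re}\zeta\geq0.$ Its energy, for $W=\ha|\phi|^2,$ is a positive multiple of $e^{2\tau\operatorname{Re}\zeta}.$ By \eqref{flux}, $\operatorname{Re}\zeta=0$ and $\zeta\psi|_{\p\Sigma}=0.$ If $\zeta=0,$ then $(L+1)\psi=0,$ and so $\psi=0.$ If $\zeta\neq0,$ Theorem \ref{supp} gives $\psi=0.$ This proves the claim.

After decreasing $c,$ every solution with data in $\mch^{j+k_0}$ is therefore $O(e^{-c\tau})$ in $\mch^j.$ By the uniform boundedness principle,
\begin{gather*}
\|S(\tau)\|_{\mch^{j+k_0}\to\mch^j}\leq C_je^{-c\tau}.
\end{gather*}
By interpolation this holds for all real $j\geq0.$ By Lemma \ref{red}, $S(\tau)$ is also uniformly bounded on $\mch^0.$ Interpolating between these two bounds with parameter $\eps/k_0,$ and taking $j=\sigma k_0/\eps,$ gives \eqref{dec} with $\gamma=c/k_0.$
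\end{proof}

If $\Box_G\phi-\phi=\Phi,$ then by \eqref{boxt}
\begin{gather}
\phi[\tau]=S(\tau-\tau_0)\phi[\tau_0]-\int_{\tau_0}^\tau S(\tau-\tau')\left(0,a^{-1}\Phi(\tau')\right)d\tau', \label{duh}
\end{gather}
and therefore
\begin{gather}
\|\phi[\tau]\|_\sigma\leq Ce^{-\gamma\eps(\tau-\tau_0)}\|\phi[\tau_0]\|_{\sigma+\eps}+C\int_{\tau_0}^\tau e^{-\gamma\eps(\tau-\tau')}\|\Phi(\tau')\|_{H^{\sigma+\eps}}d\tau'. \label{gain}
\end{gather}
So $\phi$ has $1-\eps$ more derivatives than $\Phi,$ uniformly in time. For solutions of \eqref{nlw} we use this with
\begin{gather*}
\Phi=F(\phi),\qquad F(\phi)=W'(z,\phi)-\phi.
\end{gather*}
We recall Moser's inequality: for $k\geq0,$ $\|F(\phi)\|_{H^k}\leq C(1+\|\phi\|_{H^k}),$ where $C$ depends on $\sup|\phi|.$

\begin{lemma}\label{smooth} Let $\phi$ be a smooth bounded solution of \eqref{nlw} on $[0,T)\times\Sigma,$ $T\leq\infty.$ Then each derivative of $\phi$ is bounded, in terms of $\sup|\phi|$ and finitely many derivatives of $\phi[0],$ independently of $T.$
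\end{lemma}
\begin{proof} Fix an integer $k\geq1$ and $T'<T,$ and let $M=\sup_{[0,T']}\|\phi[\tau]\|_{k-\ha}.$ By \eqref{gain} with $\eps=\ha,$ Moser's inequality, and interpolation between $L^2$ and $H^{k+\ha},$
\begin{gather*}
M\leq C+C\sup_{[0,T']}\|\phi(\tau)\|_{H^k}\leq C+CM^{\frac{2k}{2k+1}}.
\end{gather*}
So $M$ is bounded independently of $T'.$ The equation gives the higher derivatives in $\tau.$
\end{proof}

\section{The Proof of Theorem \ref{rig}}\label{rigid}

To apply Theorem \ref{supp} we need

\begin{prop}\label{anal} Let $U$ be a solution of \eqref{nlw} on $\mr\times\Sigma$ which is bounded together with each of its derivatives. Then for some $\rho>0,$ $U$ and $W''(z,U)$ extend smoothly to $\{|\operatorname{Im}\tau|<\rho\}\times\Sigma,$ holomorphically in $\tau.$
\end{prop}
\begin{proof} Let $\mcb^k$ be the space of bounded continuous functions from $\mr$ to $H^k(\Sigma;\mc^l).$ Fix an integer $k>\frac{n+1}2.$ Let $\mcg\Phi(\tau)$ be the first component of
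\begin{gather*}
-\int_0^\infty S(\tau')\left(0,a^{-1}\Phi(\tau-\tau')\right)d\tau'.
\end{gather*}
Letting $\tau_0\to-\infty$ in \eqref{duh} we find that
\begin{gather}
U=\mcg F(U). \label{fix}
\end{gather}
By \eqref{dec}, $\mcg:\mcb^k\to\mcb^{k+\ha}$ and $\p_\tau\mcg:\mcb^k\to\mcb^{k-\ha}$ are bounded. Interpolation gives
\begin{gather*}
\|\mcg\Phi(\cdot+\eta)-\mcg\Phi\|_{\mcb^k}\leq C|\eta|^\ha\|\Phi\|_{\mcb^k},\qquad\eta\in\mr.
\end{gather*}
Hence, if $\Pi_\delta$ is convolution in $\tau$ with $\pi^{-\ha}\delta^{-1}e^{-\tau^2/\delta^2},$
\begin{gather*}
\|(1-\Pi_\delta)\mcg\|_{\mcb^k\to\mcb^k}\leq C\delta^\ha.
\end{gather*}

Since $H^k$ is an algebra and $W$ is analytic in $\phi,$ $F$ defines a holomorphic map from a ball about $U$ in $\mcb^k$ to $\mcb^k.$ Fix $\delta$ so small that $(1-\Pi_\delta)\mcg F'(U)$ has norm at most $\ha.$ Then
\begin{gather*}
\Psi(w)=w-(1-\Pi_\delta)\mcg F(w)
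\end{gather*}
is biholomorphic from a neighborhood of $U$ onto a neighborhood of $\Psi(U).$

For small real $\zeta,$ the translate $U(\cdot+\zeta)$ is close to $U$ in $\mcb^k$ and satisfies \eqref{fix}. So
\begin{gather*}
\Psi\left(U(\cdot+\zeta)\right)=(\Pi_\delta U)(\cdot+\zeta).
\end{gather*}
The right hand side is an entire function of $\zeta$ with values in $\mcb^k.$ Therefore
\begin{gather*}
U_\zeta=\Psi^{-1}\left((\Pi_\delta U)(\cdot+\zeta)\right),\qquad |\zeta|<\rho,
\end{gather*}
is holomorphic in $\zeta,$ for $\rho$ small, and equals $U(\cdot+\zeta)$ for real $\zeta.$ This extends $U$ to the strip. If $\rho$ is small, its values stay in a compact subset of the domain where $W$ is holomorphic.

Finally, $U_\zeta=\mcg F(U_\zeta)$ by analytic continuation. Using Moser's inequality and the bound $\mcg:\mcb^j\to\mcb^{j+\ha}$ repeatedly, we see that $U_\zeta$ is bounded in every $\mcb^j.$ So the extension is smooth.
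\end{proof}

Now we prove Theorem \ref{rig}. The function $v=\p_\tau U$ satisfies $\Box_Gv=W''(z,U)v$ and vanishes on $\mr\times Y.$ By Proposition \ref{anal}, case (a) of Theorem \ref{supp} applies with $\alpha=0.$ Hence $\p_\tau U=0.$ \qed

\section{The Convergence to a Static Solution}\label{conv}

In this section we prove Theorem \ref{main}. Let $\phi$ be as in its statement and let $v=\p_\tau\phi.$ By Lemma \ref{smooth} each derivative of $\phi$ is bounded. So $E(\tau)$ decreases to a finite limit $E_\infty,$ and
\begin{gather}
E(\tau)-E_\infty=\int_\tau^\infty D(\tau')d\tau'. \label{tail}
\end{gather}

\begin{lemma}\label{omega} Every sequence $\tau_k\to\infty$ has a subsequence along which $\phi(\tau_k+\cdot)$ converges, in $C^\infty$ of compact subsets of $\mr\times\Sigma,$ to a static solution $Q$ with $J(Q)=E_\infty.$
\end{lemma}
\begin{proof} A subsequence converges to a solution $U$ on $\mr\times\Sigma$ with bounded derivatives. By \eqref{tail}, $\mcr_+U=0$ and $U$ has energy $E_\infty.$ By Theorem \ref{rig} it is static.
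\end{proof}

It remains to show that $Q$ does not depend on the sequence.

\subsection{Control by the radiation field} Fix $\alpha>0$ with $3\alpha<\min(\frac\gamma2,\min\kappa),$ and let
\begin{gather*}
\widetilde D(\tau)=e^{-2\alpha\tau}+\int_0^\infty e^{-2\alpha|\tau-\tau'|}D(\tau')d\tau'.
\end{gather*}
This function is bounded on $[0,\infty),$ and
\begin{gather}
\widetilde D(\tau)\leq e^{2\alpha|\tau-\tau'|}\widetilde D(\tau'). \label{slow}
\end{gather}

\begin{prop}\label{obs} There exists $C,$ depending on $\phi,$ such that $\|v[\tau]\|_0^2\leq C\widetilde D(\tau)$ for all $\tau\geq0.$
\end{prop}
\begin{proof} Let $q(\tau)=\|v[\tau]\|_0\,\widetilde D(\tau)^{-\ha},$ and suppose that $q(T_k)\to\infty$ for some sequence $T_k.$ Since $q(\tau)\leq Ce^{\alpha\tau},$ the function $q(\tau)e^{-2\alpha|\tau-T_k|}$ attains its maximum on $[0,\infty)$ at some point $\tau_k.$ Then $q(\tau_k)\geq q(T_k),$ so $q(\tau_k)\to\infty$ and $\tau_k\to\infty.$ Moreover $q(\tau)\leq e^{2\alpha|\tau-\tau_k|}q(\tau_k).$

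Let $v_k=v(\tau_k+\cdot)/\|v[\tau_k]\|_0.$ By \eqref{slow},
\begin{gather}
\|v_k[0]\|_0=1,\qquad\|v_k[\tau]\|_0\leq e^{3\alpha|\tau|},\quad\tau\geq-\tau_k. \label{norm}
\end{gather}
We have $\Box_Gv-v=F'(\phi)v,$ and $F'(\phi)$ has bounded derivatives. So \eqref{gain}, with $\eps=\ha$ and $\tau_0=0,$ gives for $\sigma\geq0$
\begin{gather*}
\|v_k[\tau]\|_{\sigma+\ha}\leq C_\sigma\frac{e^{-\frac\gamma2(\tau+\tau_k)}}{\|v[\tau_k]\|_0}+C_\sigma\int_{-\tau_k}^\tau e^{-\frac\gamma2(\tau-\tau')}\|v_k[\tau']\|_\sigma\,d\tau'.
\end{gather*}
As $\|v[\tau_k]\|_0\geq q(\tau_k)e^{-\alpha\tau_k}$ and $\alpha<\frac\gamma2,$ the first term is at most $C_\sigma e^{-\alpha\tau}$ for large $k.$ Starting from \eqref{norm}, and using $3\alpha<\frac\gamma2,$ we obtain by induction
\begin{gather*}
\|v_k[\tau]\|_\sigma\leq C_\sigma e^{3\alpha|\tau|}\quad\text{ for all }\sigma\geq0\text{ and }\tau\geq-\tau_k.
\end{gather*}

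So along a subsequence $v_k$ converges in $C^\infty$ of compact sets to a function $w,$ with $\|w[0]\|_0=1,$ whose derivatives are $O(e^{3\alpha|\tau|}).$ By Lemma \ref{omega} we may assume that $\Box_Gw=W''(z,Q)w,$ with $Q$ static. On the other hand,
\begin{gather*}
\int_{-\tau_k}^\infty e^{-2\alpha|\tau|}\int_{\p\Sigma}|v_k|^2dS\,d\tau\leq q(\tau_k)^{-2}\longrightarrow0.
\end{gather*}
Hence $w=0$ on $\mr\times\p\Sigma.$ Since $3\alpha<\kappa,$ case (b) of Theorem \ref{supp} gives $w=0,$ which is a contradiction.
\end{proof}

\subsection{The \L ojasiewicz--Simon inequality} We use the following case of Theorem 3 of \cite{simon}. Consider a functional $\int(\ha|d\psi|^2+W(z,\psi))$ on a closed Riemannian manifold with a smooth positive density, where $W$ is analytic in $\psi.$ Then each smooth critical point has a $C^3$ neighborhood in which the variation of the functional, raised to a power $1-\theta$ with $\theta\in(0,\ha],$ is bounded by a multiple of the $L^2$ norm of its gradient.

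Although $L$ degenerates at $\p\Sigma,$ the functional $J$ is of this type. Let $\widehat\Sigma$ be the closed manifold obtained from $\Sigma\times\mathbb S^1_\varphi$ by collapsing the circles over $\p\Sigma,$ with coordinates $(x\cos\varphi,x\sin\varphi,y)$ near the collapsed set. Smooth functions on $\Sigma$ are the same as smooth rotation invariant functions on $\widehat\Sigma.$ Let $\widehat N>0$ be a smooth function on $\intx$ equal to $N/\kappa$ near the boundary. The metric $N^2g+\widehat N^2d\varphi^2$ equals $e^{2\omega}(dx^2+x^2d\varphi^2+h)$ near the collapsed set, so it is smooth on $\widehat\Sigma.$ For this metric and the smooth positive density $d\nu\,d\varphi,$ the above functional restricts to $2\pi J$ on invariant functions.

Thus, for every static solution $Q$ there exists $\theta\in(0,\ha]$ such that
\begin{gather}
|J(\psi)-J(Q)|^{1-\theta}\leq C\|L\psi+W'(z,\psi)\|_{L^2(\Sigma)} \label{loj}
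\end{gather}
for all smooth $\psi$ close to $Q$ in $C^3(\Sigma).$ If $Q$ is non-degenerate we may take $\theta=\ha.$ Indeed, the elliptic estimate for invariant functions on $\widehat\Sigma$ then bounds $\|\psi-Q\|_{H^2(\widehat\Sigma)}$ by the right hand side of \eqref{loj}, and $|J(\psi)-J(Q)|\leq C\|\psi-Q\|^2_{H^1(\widehat\Sigma)}.$

\subsection{The end of the proof of Theorem \ref{main}} The limits given by Lemma \ref{omega} form a compact subset of $C^3(\Sigma),$ on which $J=E_\infty,$ and $\phi(\tau)$ approaches this set. Cover it by finitely many neighborhoods in which \eqref{loj} holds, and let $\theta$ be the least of the exponents. By \eqref{boxt},
\begin{gather*}
L\phi+W'(z,\phi)=-a\p_\tau v+Bv,
\end{gather*}
and the $L^2$ norm of the right hand side is at most $C\|v[\tau]\|_0.$ Since $E=J(\phi)+\ha\int a|v|^2d\nu,$ Proposition \ref{obs} gives, for large $\tau,$
\begin{gather*}
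E(\tau)-E_\infty\leq C\|v[\tau]\|_0^{\frac1{1-\theta}}+C\|v[\tau]\|_0^2\leq C\widetilde D(\tau)^{\frac1{2-2\theta}}.
\end{gather*}
Let $\widetilde E(\tau)=\int_\tau^\infty\widetilde D(\tau')d\tau'.$ By Fubini's theorem and \eqref{tail},
\begin{gather}
\widetilde E(\tau)\leq\frac1{2\alpha}\widetilde D(\tau)+\frac1\alpha\left(E(\tau)-E_\infty\right)\leq C\widetilde D(\tau)^{\frac1{2-2\theta}}. \label{etil}
\end{gather}
Therefore, with positive constants $c$ and $c',$
\begin{gather*}
-\frac{d}{d\tau}\widetilde E^\theta=\theta\widetilde E^{\theta-1}\widetilde D\geq c\widetilde D^\ha\geq c'\|v[\tau]\|_0.
\end{gather*}
So $\|\p_\tau\phi\|_{H^1}$ is integrable, and $\phi(\tau)$ converges in $H^1$ to a function $Q,$ which is a static solution by Lemma \ref{omega}. Moreover
\begin{gather*}
\|\phi(\tau)-Q\|_{H^1}\leq C\widetilde E(\tau)^\theta.
\end{gather*}

By \eqref{etil}, $\widetilde E'\leq-c\widetilde E^{2-2\theta}.$ Hence $\widetilde E=O(\tau^{-1/(1-2\theta)})$ if $\theta<\ha,$ and $\widetilde E$ decays exponentially if $\theta=\ha.$ If $Q$ is non-degenerate we may repeat the argument with $\theta=\ha,$ since we now know that $Q$ is the only limit. Interpolation with the bounds of Lemma \ref{smooth}, on the sets $[\tau,\tau+1]\times\Sigma,$ gives \eqref{rate} and its exponential version. Finally \eqref{unit} is \eqref{tail} at $\tau=0.$ \qed

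\section{Arbitrary Data and Generic Data}\label{large}

In this section $n=2$ and $W$ satisfies \eqref{coer}. We may assume that $3\leq p<5$ and, after adding a constant to $W,$ that $W\geq c|\phi|^2.$

\subsection{Global bounds} We begin with the first assertion of Theorem \ref{all}. Let $\phi$ be the smooth solution with the given data, and let $[0,T)$ be its maximal interval of existence. A smooth solution can be continued as long as it stays bounded, so it is enough to show that $\sup|\phi|<\infty.$ The constants below depend on the data, but not on $T.$

By Lemma \ref{red}, $\|\phi[\tau]\|_0\leq C.$ We use the local Strichartz estimate for smooth metrics in dimension $3+1,$ see \cite{kap,tat}: on an interval $I$ of length at most $1$ starting at $\tau_0,$
\begin{gather*}
\|\phi\|_{L^4(I;L^{12})}\leq C\left(\|\phi[\tau_0]\|_0+\|\Box_G\phi\|_{L^1(I;L^2)}\right).
\end{gather*}
It holds on $\Sigma$ by extension to a closed manifold, as in section \ref{state}. The space $L^5L^{10}$ lies between $L^4L^{12}$ and $L^\infty L^6,$ so
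\begin{gather*}
\|W'(\phi)\|_{L^1(I;L^2)}\leq C|I|^{1-\frac p5}\left(1+\|\phi\|_{L^4(I;L^{12})}\right)^p.
\end{gather*}
A continuity argument on short intervals shows that $\|\phi\|_{L^4(I;L^{12})}\leq C$ for every $I\subset[0,T)$ of length at most $1.$

Let $\sigma_0=\frac{p-1}4\in[\ha,1)$ and $\frac1b=\ha-\frac{p-1}{12}.$ Then $H^{\sigma_0}\subset L^b,$ and H\"older's inequality gives
\begin{gather*}
\|F(\phi)\|_{H^1}\leq C\left(1+\|\phi\|_{L^{12}}\right)^{p-1}\left(1+\|\phi\|_{H^{1+\sigma_0}}\right).
\end{gather*}
Since $p-1<4,$ the first factor has bounded integral over unit intervals. Fix $\sigma\in(\sigma_0,1)$ and $T'<T,$ and let $M=\sup_{[0,T']}\|\phi[\tau]\|_\sigma.$ By \eqref{gain} with $\eps=1-\sigma,$ and interpolation between $H^1$ and $H^{1+\sigma},$
\begin{gather*}
M\leq C+CM^{\sigma_0/\sigma}.
\end{gather*}
So $M\leq C,$ independently of $T'.$ As $H^{1+\sigma}\subset L^\infty,$ the solution is bounded, and $T=\infty.$

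\subsection{Generic limits are stable} The second assertion of Theorem \ref{all} will follow from

\begin{lemma}\label{unst} Let $Q$ be a static solution which is not stable. There exists $\eps>0$ such that, for every $k\geq0,$ the set
\begin{gather*}
\mathcal A(Q,k)=\left\{\phi[0]\in C^\infty(\Sigma;\mr^l)^2:\ |\phi-Q|\leq\eps\text{ on }[k,\infty)\times\Sigma\right\}
\end{gather*}
is closed and has empty interior.
\end{lemma}
\begin{proof} The set is closed because solutions depend continuously on their data. To study its interior we use the static slices. The operator $A=N^2(L+W''(Q))$ is self-adjoint on $\mathfrak H=L^2(\intx,N^n\dvol_g),$ since $g$ is complete. Its quadratic form is $\int(|d\psi|^2+W''(Q)\psi\cdot\psi)d\nu,$ which is negative for some $\psi\in C^\infty(\Sigma).$ In the collar, $N^n\dvol_g$ is comparable to $dr\,dS.$ So cutting $\psi$ off by $\chi(r/R)$ changes the form by $O(R^{-1}),$ and $A$ has negative spectrum. As $N^2W''(Q)$ tends to zero at infinity, the negative spectrum is discrete. Choose $\psi_0$ and $0<b'<b$ with
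\begin{gather*}
A\psi_0=-b^2\psi_0,\qquad\|\psi_0\|_{\mathfrak H}=1,\qquad -b'^2\notin\operatorname{spec}A.
\end{gather*}
Then
\begin{gather}
\|(\zeta^2+A)^{-1}\|\leq C(1+|\zeta|)^{-1}\quad\text{ on the line }\operatorname{Re}\zeta=b'. \label{line}
\end{gather}
Fix $w_1\in C_0^\infty(\intx)$ with $\|w_1\|_{\mathfrak H}=1$ and $\lan w_1,\psi_0\ran\geq\ha,$ and let $K$ be its support.

Suppose that $\phi[0]$ is an interior point of $\mathcal A(Q,k).$ Choose $t_0$ so large that $\tau>k$ on $\{t=t_0\}\times K.$ Add $(0,\eta w_1)$ to the Cauchy data of $\phi$ on $\{t=t_0\},$ and solve backwards in the region $\{\tau\geq0,\ t\leq t_0\}.$ This region is compact, because $\beta\to-\infty$ at $\p X,$ so this can be done for small $\eta>0.$ By finite speed of propagation the solution is unchanged near $\{\tau=0,\ t=t_0\}.$ Keeping the data of $\phi$ on the rest of $\{\tau=0\},$ we obtain a solution $\phi^\eta$ on $[0,\infty)\times\Sigma$ such that $\phi^\eta[0]\to\phi[0]$ as $\eta\to0.$ Fix $\eta>0$ with $\phi^\eta[0]\in\mathcal A(Q,k).$

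For $t\geq0$ let $w(t)$ be the restriction of $\phi^\eta-\phi$ to the static slice at time $t_0+t,$ extended by zero where $\tau<0.$ It is supported within distance $t$ of $K,$ where $\tau>k.$ So $|w|\leq2\eps,$ and $\|w(t)\|_{\mathfrak H}=O(1+t^\ha).$ If $\eps\leq1,$ then
\begin{gather*}
\p_t^2w+Aw=R,\qquad\|R(t)\|_{\mathfrak H}\leq C\eps\|w(t)\|_{\mathfrak H},\qquad w(0)=0,\quad\p_tw(0)=\eta w_1.
\end{gather*}
Here and below $C$ depends only on $G,$ $W,$ $Q,$ $b$ and $b'.$ The Laplace transforms are defined for $\operatorname{Re}\zeta>0,$ and
\begin{gather}
(\zeta^2+A)\widehat w(\zeta)=\eta w_1+\widehat R(\zeta). \label{lap}
\end{gather}
Let $M$ be the norm of $e^{-b't}w$ in $L^2((0,\infty);\mathfrak H).$ By \eqref{line} and Plancherel's theorem, $M\leq C\eta+C\eps M.$ So $M\leq C\eta$ if $\eps$ is small. Now set $\zeta=b$ in \eqref{lap} and pair with $\psi_0.$ We find
\begin{gather*}
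\frac\eta2\leq\|\widehat R(b)\|_{\mathfrak H}\leq C\eps M\leq C\eps\eta,
\end{gather*}
which is impossible for small $\eps.$
\end{proof}

Since $C^0(\Sigma;\mr^l)$ is separable, the static solutions which are not stable are covered by countably many open balls with centers $Q_i$ and the radii given by Lemma \ref{unst}. If the limit of $\phi$ is not stable, then $\phi[0]\in\mathcal A(Q_i,k)$ for some $i$ and some integer $k.$ So such data form a meager set. This ends the proof of Theorem \ref{all}. \qed

\subsection{The proof of Theorem \ref{hair}} By Theorem \ref{all}, Baire's theorem and Lemma \ref{boch}, for a dense set of data the limit is a constant $Q$ with $W'(Q)=0$ and $W''(Q)\geq0.$ The critical points of $W$ are non-degenerate, so $W''(Q)>0.$ Then $Q$ is a local minimum of $W,$ it is a non-degenerate static solution, and the convergence is exponential. It remains to show that the data which converge to such a $Q$ form an open set.

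Choose $\eps_0>0$ such that $W''>0$ on $[Q-\eps_0,Q+\eps_0].$ Suppose that $\phi$ converges to $Q,$ and let $\eta\in(0,1)$ and a large $j$ be given. By \eqref{rate} and continuous dependence, there is a time $T$ such that
\begin{gather*}
\|\phi_1[T]-(Q,0)\|_j<\eta
\end{gather*}
for all solutions $\phi_1$ whose data are close enough to $\phi[0].$ Consider the times after $T$ up to which $|\phi_1-Q|\leq\eps_0.$ Lemma \ref{red}, applied to $\phi_1-Q$ and the potential $W(Q+\cdot)-W(Q),$ gives $\|\phi_1-Q\|_{H^1}\leq C\eta.$ Lemma \ref{smooth} gives $\|\phi_1-Q\|_{H^3}\leq C,$ with $C$ independent of $\eta$ and $T.$ By interpolation $|\phi_1-Q|\leq C\eta^\ha,$ which is less than $\eps_0$ if $\eta$ is small. So $|\phi_1-Q|\leq\eps_0$ for all $\tau\geq T.$

The limit $Q_1$ of $\phi_1$ is therefore a static solution with $|Q_1-Q|\leq\eps_0.$ Multiplying its equation by $Q_1-Q$ gives
\begin{gather*}
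\int_\Sigma\left(|dQ_1|^2+W'(Q_1)(Q_1-Q)\right)d\nu=0.
\end{gather*}
Both terms are non-negative, and the second one is positive where $Q_1\neq Q.$ Hence $Q_1=Q,$ and Theorem \ref{hair} is proved. \qed

\end{document}
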